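\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mo}{\mathcal{O}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\mv}{\mathcal{V}}
\newcommand{\ft}{\mathfrak{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ls}{|L|}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bk}{\mathbb{K}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ev}{ev}
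\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\depth}{depth}

\begin{document}
\title{Strange duality for 1-dimensional sheaves on an arbitrary surface.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth complex projective surface. We prove Le Potier's strange duality between sheaves of rank $r\geq2$ on $X$ with fixed determinant and 1-dimensional sheaves supported on the integral curves of a linear system $|L|$. The second Chern class and $L$ are required to be large, but the two bounds are independent of each other. There is no hypothesis on the Kodaira dimension or the Hodge numbers of $X$. As a consequence, K-theoretic Donaldson invariants count the sections of the direct images of theta line bundles under the Hilbert-Chow morphism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}
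\subsection{The main result.}
The ground field is $\bc$.

Let $X$ be a connected smooth projective surface and $H$ a very ample divisor. Fix $r\geq2$ and a line bundle $\Lambda$. Denote by $N_n$ the moduli space of $\mu_H$-stable sheaves of rank $r$ with determinant $\Lambda$ and $c_2=n$.

Let $L$ be a very ample line bundle such that $r$ divides $\Lambda.L$. Let $M$ be the moduli space of 1-dimensional semistable sheaves with determinant $L$ and Euler characteristic $-\Lambda.L/r$, and let $\pi:M\to\ls$ be the Hilbert-Chow morphism. We write $\ls^{int}$ for the set of integral curves and put $M^{int}=\pi^{-1}(\ls^{int})$.

We have $\chi(E\otimes F)=0$ for $E\in N_n$ and $F\in M^{int}$. The lines $\det R\Gamma(E\otimes F)^{-1}$ form a line bundle $\lambda(L)\boxtimes\Theta_n$ on $N_n\times M^{int}$, where $\Theta_{n+1}\cong\Theta_n\otimes\pi^*\mo_{\ls}(1)$. Its canonical section $\vartheta_n$ vanishes where $H^0(E\otimes F)\neq0$, and defines the strange duality map (see \cite{Dan,MO2})
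\[SD_{n,L}:H^0(N_n,\lambda(L))^\vee\longrightarrow H^0(M^{int},\Theta_n).\]

Yuan \cite{Y3} computed $R^i\pi_*\mo_M$ for a class of surfaces with $H^2(\mo_X)=0$ and $L.K_X<0$. This gives the cohomology of the line bundles pulled back from $\ls$. The bundles $\Theta_n$ are ample on the fibers of $\pi$, and their sections are the subject of Le Potier's conjecture, which for $X=\p^2$ predicts that the strange duality map is bijective. We prove that in a stable range the prediction is correct on every surface.

\begin{thm}\label{main}
Let $X,H,r,\Lambda$ be as above, and let $\mathcal K$ be the cone over a compact subset of the ample cone of $X$. There are integers $n_0$ and $k_0$ such that $SD_{n,L}$ is an isomorphism for all $n\geq n_0$ and all $L\in\mathcal K$ with $r\mid\Lambda.L$ and $L.H\geq k_0$.
\end{thm}

The integer $n_0$ does not depend on $L$, and $k_0$ does not depend on $n$. So one may fix either moduli space and let the other vary. For the classes considered by Le Potier the theorem takes the following form.

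\begin{thm}\label{special}
Let $M(r,0,n)$ be the moduli space of $H$-semistable sheaves of rank $r$ with trivial determinant and $c_2=n$. Take $\Lambda=\mo_X$ and $L=kH$. Let $\overline M\subset M$ be the closure of $M^{int}$, with its reduced structure, and let $\Theta$ be the line bundle with fibers $\det R\Gamma(F)^{-1}$. Then for $n\geq n_0$ and $k\geq k_0$ strange duality gives
\[H^0(M(r,0,n),\lambda(kH))^\vee\cong H^0(\overline M,\Theta^{r}\otimes\pi^*\mo_{\ls}(n)).\]
\end{thm}

\begin{coro}\label{cor}
In the range of Theorem \ref{main}, the sections $\vartheta_n(E,\cdot)$ span $H^0(M^{int},\Theta_n)$. The sections $\vartheta_n(\cdot,F)$, for $F$ a line bundle on a smooth curve of $\ls$, span $H^0(N_n,\lambda(L))$. Moreover
\[h^0(\ls^{int},\pi_*\Theta_n)=\chi(\overline N_n,\lambda(L)),\]
where $\overline N_n$ is the Gieseker moduli space for a general polarization sufficiently close to $L-rK_X$. The right hand side is a K-theoretic Donaldson invariant in the sense of \cite{GNY}.
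\end{coro}
\begin{proof}
Both moduli spaces are integral, so evaluations at the points of a dense open set span the dual of a space of sections. The first two claims therefore say that $SD_{n,L}$ and its transpose are surjective. The formula follows from Theorem \ref{main} and the vanishing (\ref{KV}) below.
\end{proof}

\begin{rem}
Earlier results depend on the geometry of special surfaces. For rational surfaces see \cite{Dan,Abe,Y1,GY,BGJ}. For K3, abelian and elliptic surfaces see \cite{MO3,MO4,Mak}, which use Fourier-Mukai transforms. The closest result is due to Yuan \cite{Y2}: on $\p^2$ with $\Lambda$ trivial, the strange duality map is injective for all $n\geq r$, and it is bijective if $n\leq r+1$ or $\deg L\leq3$. Our proof uses this injectivity. We know of no earlier case with $r\geq2$ on a surface of general type.
\end{rem}

\begin{rem}
We obtain no explicit value for $n_0$. The theorem says nothing about small $n$ or small $L$, about components of $M$ that miss $M^{int}$, or about two classes of positive rank.
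\end{rem}

\begin{rem}
Here is the plan. Modifying a sheaf at a point makes $\bD=\bigoplus_nH^0(N_n,\lambda(L))^\vee$ a graded module over the homogeneous coordinate ring of $\ls$. The fiber at $C$ of the associated sheaf $\mv$ is dual to a space of theta functions for vector bundles on $C$, and this identifies $\mv(n)$ with $\pi_*\Theta_n$ over $\ls^{int}$. Vanishing theorems for sheaves on blow-ups of $X$ then produce regular sequences on $\bD$. These allow us to recover $\bD$ from $\mv|_{\ls^{int}}$.

Several ideas come from elsewhere. Proposition \ref{blow} is modelled on the blow-up formulas of \cite{NY,GY}. Lemma \ref{quot} adapts the enumerative method of \cite{Bel,MO1}, and gluing bundles at a node is the method of \cite{NR}. Yamada \cite{Yam} studied the singularities of $N_n$ through the rank of the quadratic part of their equations, which is the rank appearing in Lemma \ref{dich}.
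\end{rem}

The proofs occupy the next section.

\section{Proof of the main result.}
\subsection{Sheaves with large second Chern class.}
Let $\rho:S\to X$ be a composition of blow-ups at points, possibly the identity. We keep the names $H$ and $\Lambda$ for their pullbacks. Let $\ft_n$ be the stack of torsion-free sheaves $E$ on $S$ of rank $r$ with $c_2=n$, together with an isomorphism $\det E\cong\Lambda$. Its expected dimension is
\[d_n=2rn-(r-1)\Lambda^2-(r^2-1)\chi(\mo_S).\]
Call an ample $\mathbb Q$-divisor $h$ on $S$ \emph{$a$-admissible} if $h-H$ is nef and $h.H\leq a$. Let $\ft_n(a)$ be the open substack of those $E$ for which $\mu_{h,\max}(E)-\mu_h(E)\leq a$ for some $a$-admissible $h$. We always take $a$ so large that such an $h$ exists. Choose $P=\mo_S(m_0H)$ with an injection $K_S\subset P$. A \emph{Higgs field} on $E$ is a nonzero traceless map $E\to E\otimes P$.

\begin{prop}\label{sing}
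Fix $S$, $a$, $m_0$ and $c\geq3$. The following hold for $n\gg0$.
\begin{enumerate}
\item $\ft_n(a)$ is a local complete intersection of dimension $d_n$ with rational singularities.
\item The sheaves having a Higgs field form a locus of codimension $\geq c$ in $\ft_n(a)$.
\item For every $a$-admissible $h$, the sheaves that are not $\mu_h$-stable form a locus of codimension $\geq c$ in $\ft_n(a)$.
\end{enumerate}
\end{prop}

We postpone the proof to \S\ref{lct} and record two consequences for $n\gg0$.

(A) The groups $H^0$ and $H^1$ of a line bundle do not change on removing a locus of codimension $\geq3$. So they do not depend on $a$, and they can be computed on the $\mu_h$-stable sheaves without Higgs fields, for any $a$-admissible $h$. Also, $\ft_n(a)$ is irreducible by (3) and \cite{GL,OG}.

(B) Let $Y\subset S$ be a point or a curve, and write $I_Y$ as a quotient of $\mo(-D)^{\oplus k}$. Enlarge $m_0$ so that $K_S(D)\subset P$. If $E$ has no Higgs field, then $\Ext^2(E,E(-D))_0=0$, and hence $\Ext^2(E,E\otimes^LI_Y)_0=0$. Thus derived restriction to $Y$ is smooth at $E$. In particular the sheaves that are singular at a given point have codimension $\geq3$. So the general sheaf is locally free, and the sheaves that are singular somewhere on a given curve have codimension $\geq2$.

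For a line bundle $L$ on $S$, let $\lambda(L)$ be the line bundle on $\ft_n$ with fibers
\[\lambda(L)_E=\det R\Gamma(E)^{-1}\otimes\det R\Gamma(E\otimes L^{-1}).\]
The determinant is fixed, so $\det R\Gamma(E\otimes^L\bc_x)$ is trivial. Hence $\lambda(L)$ is additive in $L$ and agrees with the bundle in the introduction. For $r\mid\Lambda.L$ put
\[\Gamma_n(S,L)=H^0(\ft_n(a),\lambda(L)).\]
By (A), $\Gamma_n(X,L)=H^0(N_n,\lambda(L))$.

\begin{prop}\label{van}
Assume that $r\mid\Lambda.L$ and that a positive multiple of $h_0=L-rK_S$ is a limit of $a$-admissible classes. Then $H^1(\ft_n(a),\lambda(L))=0$ in each of the following cases.
\begin{enumerate}
\item $h_0$ is ample, and $n$ exceeds a bound independent of $L$.
\item $h_0-B$ is ample for some effective $\rho$-exceptional $\mathbb Q$-divisor $B$, and $n$ exceeds a bound depending on $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Walls are locally finite in the positive cone. Choose a general ample $h$ close to $h_0$, in a chamber whose closure contains $h_0$. After rescaling $h$ and enlarging $a$ by a fixed amount, the $h$-semistable sheaves lie in $\ft_n(a)$. Their moduli space $\overline N_n$ has rational singularities by Proposition \ref{sing} and Boutot's theorem \cite{Bou}.

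The Jordan-H\"older factors of a semistable sheaf have numerically proportional classes. So $\lambda(L)$, the bundle $\det R\Hom(E,E)$ and the $r$-th power of any $\lambda(L')$ descend to $\overline N_n$. The second of these descends to the dualizing sheaf $\omega$, and Grothendieck-Riemann-Roch gives $\omega=\lambda(rK_S)$ in $\Pic(\overline N_n)_{\mathbb Q}$ \cite[\S8.3]{HL}. Thus $\lambda(L)\otimes\omega^{-1}=\lambda(h_0)$ in this group.

By the theorems of Le Potier and Li \cite[\S8.2]{HL}, $\lambda(h)$ is nef and big for every $h$ in the chamber. Hence $\lambda(h_0)$ is nef. By (A), bigness does not depend on the chamber in which it is tested. An ample class is a positive combination of nearby general ones, so $\lambda(h_0)$ is big in case (1), and $\lambda(h_0-B)$ is big in case (2). In case (2) the general $E$ is trivial on each component $B_i\cong\p^1$ of $B$, by (B). So $\lambda(B_i)=\det R\Gamma(E|_{B_i}(-1))^{-1}$ has a nonzero section, and $\lambda(h_0)$ is again big. The Kawamata-Viehweg theorem now gives
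\begin{equation}\label{KV}H^i(\overline N_n,\lambda(L))=0\qquad(i>0),\end{equation}
and we conclude by (A).
\end{proof}

\subsection{Adding a point.}
If $C$ is the divisor of a section $f\in H^0(L)$, then $f$ identifies $\lambda(L)_E$ with $\det R\Gamma(E|_C)^{-1}$. Suppose that $E$ is locally free at $x$, and let $E'$ be the kernel of a surjection $E\to\bc_x$. Then $\lambda(L)_{E'}=\lambda(L)_E\otimes L_x$. For $x\notin C$ this identification is $f(x)$ times the one coming from $E'|_C=E|_C$, and we use this to fix its sign.

For $s\in\Gamma_{n+1}(S,L)$, the value $s(E')$ is constant on the projective space of surjections $E\to\bc_x$. The pairs $(E,x)$ with $E$ singular at $x$ have codimension $\geq2$. So we obtain a map
\[\partial:\Gamma_{n+1}(S,L)\to\Gamma_n(S,L)\otimes H^0(L),\qquad(\partial_xs)(E)=s(E').\]
Modifications at distinct points commute. Therefore
\[\bD(S,L)=\bigoplus_{n\gg0}\Gamma_n(S,L)^\vee\]
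is a graded module over $\bA=\operatorname{Sym}H^0(L)^\vee$, on which the linear form $\ev_x$ acts by the transpose of $\partial_x$. The lower limit for $n$ does not depend on $L$.

\begin{prop}\label{blow}
Let $\sigma:S'\to S$ be the blow-up at $x$, with exceptional curve $B$, and let $L'=\sigma^*L(-B)$. For $n$ above a bound independent of $L$ there is an exact sequence
\[0\to\Gamma_n(S',L')\to\Gamma_n(S,L)\xrightarrow{\ \partial_x\ }\Gamma_{n-1}(S,L)\otimes L_x.\]
The first map commutes with $\partial_y$ for $y\neq x$. The map $\partial_x$ is surjective if $H^1(\lambda(L'))=0$ on the stack $\ft_n(a)$ of $S'$.
\end{prop}
\begin{proof}
Fix an admissible $h$ on $S$. Choose an admissible $h'$ on $S'$ close to $\sigma^*h$, in a chamber whose closure contains $\sigma^*h$. Let $\mathfrak U$ be the stack of $\mu_{h'}$-stable sheaves $\hat E$ on $S'$ that have no Higgs field and satisfy $h^1(\hat E|_B(-1))\leq1$.

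By (B), restriction to $B$ is a smooth map to the stack of sheaves of rank $r$ and degree $0$ on $\p^1$. In that stack, torsion of length $l$ occurs in codimension $rl$, and a vector bundle $G$ occurs in codimension $h^1(\mathcal End\,G)$. Hence the last condition defining $\mathfrak U$ removes a locus of codimension $\geq3$. Moreover the canonical section of
\[\det R\Gamma(\hat E|_B(-1))^{-1}=\lambda(\sigma^*L)\otimes\lambda(L')^{-1}\]
cuts out a reduced divisor $\mathfrak D\subset\mathfrak U$. At its general points $\hat E|_B=\mo(1)\oplus\mo^{r-2}\oplus\mo(-1)$.

On $\mathfrak U$ we have $H^1(\hat E|_B(j))=0$ for $j\geq0$, so $R^1\sigma_*\hat E=0$. Thus $\hat E\mapsto E=\sigma_*\hat E$ is a morphism to the stack of $\mu_h$-semistable sheaves on $S$ with $c_2=n$, and it pulls $\lambda(L)$ back to $\lambda(\sigma^*L)$. On $\mathfrak U\setminus\mathfrak D$ it is an open immersion with inverse $\sigma^*$. By (B) and Proposition \ref{sing}, the complement of its image has codimension $\geq2$. Consequently
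\[H^0(\mathfrak U,\lambda(\sigma^*L))=\Gamma_n(S,L),\]
and the sections vanishing on $\mathfrak D$ form $\Gamma_n(S',L')$. This inclusion is compatible with modifications away from $x$.

The complex $L\sigma^*\bc_x$ has cohomology $\mo_B$ in degree $0$ and $\mo_B(-1)$ in degree $-1$. So on $\mathfrak D$ the space
\[\Ext^1(\bc_x,E)\cong\operatorname{Tor}_1(E,\bc_x)=H^0(\hat E|_B(-1))\]
is a line. The nonsplit extension $0\to E\to E^+\to\bc_x\to0$ gives a morphism $\psi$ from $\mathfrak D$ to the stack $\ft_{n-1}(a)$ of $S$. At a general point of $\mathfrak D$, the bundle $\hat E$ splits on the formal neighborhood of $B$. There $E$ has the form $\mathfrak m_x\oplus\mo^{r-1}$, so $E^+$ is locally free at $x$. Hence $s|_{\mathfrak D}=\psi^*\partial_xs$ for all $s\in\Gamma_n(S,L)$.

The same local model shows that every $\mu_h$-stable bundle without Higgs fields is in the image of $\psi$. So $\psi^*$ is injective, which proves exactness. If $H^1(\mathfrak U,\lambda(L'))=0$, then any section $\psi^*t$ extends from $\mathfrak D$ to some $s$, and $t=\partial_xs$.
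\end{proof}

\subsection{Restriction to curves.}
Now let $S=X$ and let $L$ be very ample. Write $\Gamma_n=\Gamma_n(X,L)$ and $\bD=\bD(X,L)$. Let $\mv$ be the quasi-coherent sheaf on $\ls=\operatorname{Proj}\bA$ associated with $\bD$.

For a projective curve $C$ with a line bundle $\Lambda$, let $\Bun(C)$ be the smooth stack of rank $r$ vector bundles $G$ with an isomorphism $\det G\cong\Lambda$. Let $\ml$ be the line bundle with fibers $\det R\Gamma(G)^{-1}$, and put
\[\Th(C,\Lambda)=H^0(\Bun(C),\ml).\]
For $C\in\ls$ we use the following charts. A nowhere vanishing $p\in H^0(X,\Lambda(rm))^{r+1}$ defines a vector bundle
\[E_p=\operatorname{coker}\big(\Lambda^{-1}(-(r+1)m)\to\mo_X(-m)^{r+1}\big).\]
Let $\Bun_m(C)$ be the open substack where $G(m)$ is globally generated and has no $H^1$. Such a $G(m)$ is generated by $r+1$ general sections. So for $m\gg0$ the map $p\mapsto E_p|_C$ is smooth and surjective over $\Bun_m(C)$. In particular $\Bun(C)$ is irreducible.

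Let $R=\bc[[t_1,\dots,t_k]]$ with $k\geq0$, and let $f\in H^0(L)\otimes R$ be nonzero at the closed point. It defines a curve $C_R\subset X_R$, and the pullback of $\mv$ to $R$ is $\mv_R=\bD\otimes_{\bA}R$. For $E\in\ft_n(a)(R)$ and $n\gg0$, evaluation at $E$ gives an element
\[\delta_E\in\mv_R\otimes\lambda(L)_E=\mv_R\otimes\det R\Gamma(E|_{C_R})^{-1}.\]
The form $\ev_x$ acts on $\mv_R$ as $f(x)$. Hence
\begin{equation}\label{inv}\delta_{E'}=\delta_E\end{equation}
if $E'$ is a modification of $E$ as above at an $R$-point off $C_R$. We use (\ref{inv}) to define $\delta_E$ for every vector bundle of rank $r$ and determinant $\Lambda$ on $X_R$, by first modifying it at many points.

\begin{lemma}\label{local}
Let $E_1,E_2$ be two such bundles. Any isomorphism $E_1|_{C_R}\cong E_2|_{C_R}$ of determinant one takes $\delta_{E_1}$ to $\delta_{E_2}$.
\end{lemma}
\begin{proof}
\emph{Step 1: elementary transformations along a fixed curve.} Let $D\subset X_R$ be an ample divisor, smooth over $R$, such that $\Delta=D\cap C_R$ is finite of degree $d$. Let $W$ be a rank $r$ bundle with determinant $\Lambda(-D)$. Take a line bundle $\mn$ on $D$ and a section $e\in H^0(D,W\otimes\mn)$ that is nonzero on the closed fiber. Let $E_e\subset W(D)$ be the preimage of the subsheaf $e:\mn^{-1}(D)\to W(D)|_D$. There is an exact sequence
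\[0\to W\to E_e\to\mn^{-1}(D)\to0.\]
Up to a fixed line it identifies $\lambda(L)_{E_e}$ with the norm $\Nm(\mn|_\Delta)$. For $\deg\mn\gg0$, the map $e\mapsto\delta(e)=\delta_{E_e}$ is thus a homogeneous polynomial of degree $d$ with values in $\mv_R\otimes\Nm(\mn|_\Delta)$. For a section $g$ of a very ample line bundle on $D$ we have
\begin{equation}\label{norm}\delta(ge)=\Nm(g|_\Delta)\,\delta(e).\end{equation}
Indeed, for general $g$ and $e$ the subsheaf $E_{ge}\subset E_e$ is a modification at distinct points off $C_R$. So (\ref{inv}) gives this polynomial identity.

We claim that $\delta(e)$ depends only on $e|_\Delta$. Let $D^\circ=\operatorname{Spec}O$ be the complement of a hyperplane section missing $\Delta$. By (\ref{norm}), $\delta$ extends to the $O$-module $Q=H^0(D^\circ,W\otimes\mn)$. Its polarization $\beta$ is a linear map on $Q^{\otimes d}$ satisfying
\[\beta(ge_1,\dots,ge_d)=\Nm(g|_\Delta)\,\beta(e_1,\dots,e_d)\qquad(g\in O).\]
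The tensors $g^{\otimes d}$ span the coordinate ring of $\operatorname{Sym}^dD^\circ$. So $\beta$ factors through the restriction of $Q^{\otimes d}$ to the fiber of $(D^\circ)^d\to\operatorname{Sym}^dD^\circ$ over $\Delta$. This fiber parametrizes decompositions $\Delta=z_1+\dots+z_d$, so it is a subscheme of $\Delta^d$. The claim follows.

\emph{Step 2: both bundles lie in such a family.} For $m\gg0$ choose general maps $\mo(-m)^{r-1}\to E_i$ that agree on $C_R$. Their cokernels are $I_{Z_i}\otimes\Lambda((r-1)m)$, where the $Z_i$ are finite \'etale over $R$ and disjoint from each other and from $C_R$. For $m'\gg m$ choose a general section of $I_{Z_1\cup Z_2}\otimes\Lambda((r-1)m+m')$. Its divisor $D$ is as in Step 1. Lift this section to $E_1(m')$ and to $E_2(m')$. On $C_R$ the lifts differ by a section of $\mo(m'-m)^{r-1}$. This extends to $X_R$, so we can make the lifts agree on $C_R$.

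We now have two maps $W=\mo(-m)^{r-1}\oplus\mo(-m')\to E_i$ with the same determinant and the same restriction to $C_R$. As $D$ is smooth, their cokernels are line bundles on $D$. Hence $E_i=E_{e_i}$ with $e_i\in H^0(W\otimes\mn_i)$, and $e_1|_\Delta=e_2|_\Delta$ under an isomorphism $\mn_1|_\Delta\cong\mn_2|_\Delta$. Take $\mn$ of large degree. Choose sections $g_i$ of $\mn\otimes\mn_i^{-1}$ with \'etale divisors missing $\Delta$, such that $g_1e_1=g_2e_2$ on $\Delta$. The lemma follows from Step 1 and (\ref{inv}).
\end{proof}

\begin{prop}\label{fiber}
The sheaf $\mv$ is coherent. A section $s$ of $\ml$ on $\Bun(C_R)$ defines a linear form $\mv_R\to R$ with $\delta_E\mapsto s(E|_{C_R})$. For every $C\in\ls$ this gives an isomorphism $\Th(C,\Lambda)\cong(\mv|_{[C]})^\vee$.
\end{prop}
\begin{proof}
Fix a large $m$ such that $\Bun_m(C)\neq\emptyset$ for all $C\in\ls$. Let $R$ be the completed local ring of $\ls$ at $C$. For $n\gg0$ the space $\bD_n$ is spanned by evaluations at general bundles $E$. By (B), these restrict to $\Bun_m(C)$. So $E|_{C_R}\cong E_p|_{C_R}$ for some $p$ defined over $R$, and $\delta_E=\delta_{E_p}$ by Lemma \ref{local}. All the $\delta_{E_p}$ come from $\bD_{n_1}\otimes R$, for an $n_1$ depending only on $m$. Thus the finite-dimensional space $\bD_{n_1}$ generates every stalk of $\mv(n_1)$.

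Given $s$, the section $E\mapsto s(E|_{C_R})$ is defined outside codimension $2$, by (B). It extends to an element $s_n\in\Gamma_n\otimes R$, and $\partial s_{n+1}=s_n\otimes f$. Such a sequence is the same as a linear form on $\mv_R$.

Conversely, let $R=\bc$ and let $\varphi$ be a linear form on $\mv_R$. By Lemma \ref{local}, $\varphi(\delta_E)\in\ml_{E|_C}$ depends only on $E|_C$. It is algebraic on each chart $p\mapsto E_p|_C$, so it is a section of $\ml$ on the smooth stack $\Bun(C)$. The two constructions are inverse to each other.
\end{proof}

Let $F$ be a line bundle on a reduced curve $C$ with $\chi(F)=-\deg\Lambda/r$. Writing $F$ as a divisor on the smooth locus identifies $\det R\Gamma(G\otimes F)^{-1}$ with $\ml_G$. The canonical section then gives $\theta_F\in\Th(C,\Lambda)$. The bundle $F$ extends to any deformation $C_R$, and so does $\theta_F$.

\begin{lemma}\label{linear}
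Assume that $\ls\setminus\ls^{int}$ has codimension $\geq2$. After multiplication by nonzero constants, the maps $SD_{n,L}$ form an $\bA$-linear map $\bD\to\bigoplus_nH^0(M^{int},\Theta_n)$. Hence they induce
\begin{equation}\label{sheafmap}\mv(n)|_{\ls^{int}}\to\pi_*\Theta_n.\end{equation}
For a line bundle $F\in M^{int}$ on $C$, this map followed by evaluation at $F$ is a nonzero multiple of the form $\theta_F$ on $\mv|_{[C]}$.
\end{lemma}
\begin{proof}
The variety $M^{int}$ is normal, and $\pi$ has integral fibers on it \cite{AIK}. Apply the multiplicativity of determinants to $0\to E'\to E\to\bc_x\to0$. It shows that $\partial\vartheta_{n+1}$ and $f(x)\vartheta_n$ have the same divisor on $N_n\times X\times M^{int}$, where $f$ is the equation of the support. Regular functions on this product are constant, because $N_n$ and $\ls^{int}$ have complements of codimension $\geq2$ in normal projective varieties. This proves linearity.

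The two forms in the last assertion correspond to two sequences of sections $s_n\in\Gamma_n$ with the same divisors. Both sequences satisfy $\partial s_{n+1}=s_n\otimes f$, so they are proportional.
\end{proof}

\subsection{Theta functions on reduced curves.}
We use three known results.
\begin{itemize}
\item If $C$ is smooth of genus $g$ and $r\mid\deg\Lambda$, then $\dim\Th(C,\Lambda)=r^g$ \cite{BNR}.
\item Let $V$ be a rank $r$ bundle on such a curve. If the Quot scheme of rank one subsheaves of $V$ of a given degree is unobstructed and of expected dimension zero, then it has $r^g$ points \cite{Ox,Hol}.
\item On $\p^2$, the map $H^0(M(r,0,n),\lambda(dH))^\vee\to H^0(M,\Theta^r\otimes\pi^*\mo(n))$ is injective for all $n\geq r$ and $d>0$ \cite{Y2}. Here $M$ is integral \cite{LP}.
\end{itemize}

\begin{lemma}\label{quot}
Let $C$ be a reduced plane curve of arithmetic genus $g$. Then $\Th(C,\mo_C)$ contains $r^g$ linearly independent sections $\theta_F$.
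\end{lemma}
\begin{proof}
Subtracting general points from a very positive line bundle gives a line bundle $J$ with $H^*(C,J)=0$. Let $V$ be a very general rank $r$ bundle with determinant $J^{-1}$. Consider its subsheaves $A$ that have rank one on each component and satisfy $\chi(A)=2-2g+k$ with $k\geq0$.

For an injection $A\to V$, the map $\mathcal End_0V\to\mathcal Hom(A,V)$ is generically surjective, hence surjective on $H^1$. Also $\mathcal Ext^{>0}(A,V)=0$, since $C$ is Gorenstein. So for fixed $A$ the stack of pairs $(V,A\to V)$ is smooth of dimension
\[\dim\Bun(C)+\chi(\mathcal Hom(A,V))=\dim\Bun(C)+1-g-rk.\]
Line bundles form a stack of dimension $g-1$, and they are dense among torsion-free sheaves of rank one \cite{AIK,BGS}. Thus for very general $V$ every such $A$ is invertible and has $k=0$. It is then saturated, so it is a subbundle by the Auslander-Buchsbaum formula. Generic smoothness gives $H^*(A^{-1}\otimes V/A)=0$.

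Now smooth $C$ and extend $V$. The flat limit of a rank one subsheaf with Euler characteristic $2-2g$ is one of the above, and the relative Quot scheme is \'etale at each of these. So there are $r^g$ distinct such subbundles $A_i\subset V$. Put $F_i=A_i^{-1}$ and $G_j=(V/A_j)\oplus(A_j\otimes J)$. Then $\det G_j=\mo_C$ and $H^*(G_j\otimes F_j)=0$. For $i\neq j$ the map $A_i\to V/A_j$ is nonzero. Hence $\theta_{F_i}(G_j)\neq0$ if and only if $i=j$.
\end{proof}

\begin{prop}\label{span}
Let $C$ be a connected reduced projective curve with planar singularities, and assume $r\mid\deg\Lambda$. Then the $\theta_F$ span $\Th(C,\Lambda)$.
\end{prop}
\begin{proof}
\emph{Step 1: plane curves of degree $d\geq3$, with $\Lambda$ trivial.} Apply the previous subsection to $X=\p^2$ and $L=dH$. By Yuan's theorem and Lemma \ref{linear}, $\mv$ is torsion-free. It has rank $r^g$ by Proposition \ref{fiber}. Let $R$ be the completed local ring of $\ls$ at $C$. The forms in Lemma \ref{quot} extend to a surjection $\mv_R\to R^{r^g}$, which must be bijective. So they are a basis of $\Th(C,\mo_C)$.

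\emph{Step 2: removing a node.} Let $C'$ be obtained from $C$ by gluing two smooth points $p$ and $q$, and let $\Lambda$ be the pullback of $\Lambda'$. We show that the statement for $(C',\Lambda')$ implies it for $(C,\Lambda)$ and for $(C,\Lambda(p-q))$.

A point of $\Bun(C')$ is a pair $(G,\gamma)$, where $\gamma:G_p\to G_q$ has determinant one. By the Peter-Weyl theorem for $SL_r$, the space $\Th(C',\Lambda')$ projects onto its summands
\[\Th(C,\Lambda)\qquad\text{and}\qquad H^0(\Bun(C),\ml\otimes G_p^\vee\otimes G_q).\]
Let $F'$ be a line bundle on $C'$ with pullback $F$. Then $\theta_{F'}(G,\gamma)$ is the determinant of the map $R\Gamma(G\otimes F)\to G_q$, $v\mapsto v(q)-\gamma v(p)$. Expand it in minors of $\gamma$. The minors of size $0$ and $r$ give the first projection, which is therefore a combination of $\theta_{F(-q)}$ and $\theta_{F(-p)}$. This settles $(C,\Lambda)$.

The minors of size $r-1$ give the second projection. Its value on a line $l\subset G_p$ and a quotient line $G_q\to l'$ is the determinant of $R\Gamma(G\otimes F)\to G_p/l\oplus l'$. This equals $\theta_{F(-p)}(G^\flat)$, where
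\[G^\flat(-p)=\ker(G\to G_p/l\oplus l').\]
Every bundle with determinant $\Lambda(p-q)$ has the form $G^\flat$, and $\ml_{G^\flat}=\ml_G\otimes l^{-1}\otimes l'$. So pullback embeds $\Th(C,\Lambda(p-q))$ in the second summand. This settles $(C,\Lambda(p-q))$.

\emph{Step 3: the general case.} Embed $C$ by a sufficiently ample line bundle and project it generically to $\p^2$. Since $C$ has planar singularities, the image is obtained from $C$ by gluing pairs of smooth points. Steps 1 and 2 give the statement for all $C$ with $\Lambda$ trivial. Induction on $k$ and Step 2 give it for all $C$ with $\Lambda=\mo(\sum_{i\leq k}(p_i-q_i))$, where the points are smooth and distinct. Every $\Lambda$ has this form up to an $r$-th power.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
Choose a rational $\epsilon>0$ and $k_0$ such that, for all $L\in\mathcal K$ with $L.H\geq k_0$, the bundle $L$ is $5$-jet ample and the class
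\[L-rK_X-(4r+4)H-\epsilon(L.H)H\]
is ample. Outside codimension $2$ the curves in $\ls$ have at most one node. Such a curve is integral. Otherwise it would have two components meeting once, and the Hodge index theorem would give one of them $L$-degree $\leq2$. So $\ls\setminus\ls^{int}$ has codimension $\geq2$.

\begin{lemma}\label{regular}
Let $\xi\subset X$ be a union of two disjoint subschemes of length $1$ or $2$. Then $H^0(L|_\xi)^\vee\subset\bA_1$ has a basis that is a regular sequence on $\bD$ in all sufficiently large degrees. If $\xi$ is reduced, this holds in degrees above a bound independent of $L$.
\end{lemma}
\begin{proof}
Choose a flag of subschemes $\xi_i\subset\xi$ of length $i$. It determines successive blow-ups $S_i\to S_{i-1}$ at points $x_i$, starting from $S_0=X$. Let $B_{(i)}$ be the sum of the total transforms of the exceptional curves, and put $L_i=L(-B_{(i)})$. Then $H^0(L_i)=H^0(I_{\xi_i}\otimes L)$, the class $4H-B_{(i)}$ is nef, and
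\[L_i-rK_{S_i}=L-rK_X-(r+1)B_{(i)}.\]
Divided by $\epsilon L.H$, this class is a limit of $a$-admissible classes, with $a$ independent of $L$. It is ample if $\xi$ is reduced. In general it becomes ample on subtracting a small multiple of the exceptional $(-2)$-curves. By Propositions \ref{van} and \ref{blow}, in the stated degrees $\ev_{x_i}$ is injective on $\bD(S_{i-1},L_{i-1})$ with cokernel $\bD(S_i,L_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: $\bD_n=H^0(\ls,\mv(n))$ for $n\geq n_0$, with $n_0$ independent of $L$.} Fix two distinct points of $X$, and let $l_1,l_2$ be the regular sequence of Lemma \ref{regular}. The map $\bD_n\to H^0(\mv(n))$ is injective because $l_1$ is regular. Given a section $s$, let $j\geq0$ be minimal with $\eta=l_1^js\in\bD$. For large $i$ we have $l_2^is\in\bD$, so $l_2^i\eta\in l_1^j\bD$. If $j>0$, the regularity of $l_2$ modulo $l_1$ gives $\eta\in l_1\bD$, which contradicts minimality. Hence $s\in\bD_n$.

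\emph{Step 2: $\mv$ is locally free at reduced curves, and (\ref{sheafmap}) is an isomorphism.} Let $C$ be reduced and let $R$ be the completed local ring of $\ls$ at $C$. By Propositions \ref{fiber} and \ref{span}, the dual of $\mv|_{[C]}$ has a basis $\theta_{F_1},\dots,\theta_{F_k}$. Extending the $F_i$ gives a map $\mv_R\to R^k$ that is bijective on the closed fiber, hence bijective. Moreover $k=r^g$, where $g$ is the genus of the curves in $\ls$.

If $C$ is integral, then Lemma \ref{linear} shows in the same way that (\ref{sheafmap}) followed by evaluation at the extended $F_i$ is bijective over $R$. So (\ref{sheafmap}) is split injective over $R$. Its target is torsion-free. It has rank $r^g$, because on a smooth Jacobian $\Theta_n$ is numerically $r$ times the principal polarization. Hence (\ref{sheafmap}) is an isomorphism.

\emph{Step 3: $\depth\mv_{\mathfrak p}\geq2$ at every point $\mathfrak p$, closed or not, of the locus of nonreduced curves.} Let $Y$ be the closure of $\mathfrak p$. Choose smooth curves $D_1,D_2\in|H|$ such that some member of $Y$ misses $D_1\cap D_2$. A multiple component of a curve meets both $D_1$ and $D_2$. So a general member of $Y$ contains a scheme $\xi=2x_1\sqcup2x_2$, where $2x_i$ is a divisor on $D_i$.

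These schemes $\xi$ depend on two parameters. Hence for some $\xi$ the set $\{C\in Y:C\supset\xi\}$ has a component of codimension $\leq2$ in $Y$. Let $\mathfrak q$ be its generic point. The four linear forms of Lemma \ref{regular} vanish at $\mathfrak q$, so $\depth\mv_{\mathfrak q}\geq4$. Projective dimension does not increase under localization, so the Auslander-Buchsbaum formula gives
\[\depth\mv_{\mathfrak p}\geq\depth\mv_{\mathfrak q}-2\geq2.\]

By Steps 2 and 3, $\mv$ has depth $\geq2$ at every point outside $\ls^{int}$. Therefore
\[\bD_n=H^0(\ls,\mv(n))=H^0(\ls^{int},\mv(n))=H^0(M^{int},\Theta_n)\]
for $n\geq n_0$. The composite is $SD_{n,L}$, up to a nonzero constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
By (A), $H^0(M(r,0,n),\lambda(kH))=\Gamma_n$. The section $\vartheta_n$ is defined over $\overline M$. So $SD_{n,L}$ factors through the restriction map $H^0(\overline M,\Theta_n)\to H^0(M^{int},\Theta_n)$, which is injective. Both maps in this factorization are therefore bijective.
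\end{proof}

\subsection{An estimate for log canonical thresholds.}\label{lct}
It remains to prove Proposition \ref{sing}. The data $S,H,r,\Lambda,m_0$ are fixed. ``Bounded'' means bounded independently of $n$, of the sheaves and of the $a$-admissible class $h$. Such classes form a relatively compact subset of the positive cone.

We first note that $\dim\Hom(A,B)$ is bounded if $A$ and $B$ are torsion-free of rank $\leq r$ and $\mu_{h,\max}(B)-\mu_{h,\min}(A)$ is bounded above. Indeed, let $\mathcal G\subset\mathcal Hom(A,B)$ be the subsheaf generated by global sections. Its first Chern class is effective of bounded $h$-degree, hence of bounded $H$-degree. Its quotients have nonnegative degree. So $\mu_{H,\max}(\rho_*\mathcal G)$ is bounded, and the Le Potier-Simpson estimate \cite[\S3.3]{HL} applies. In particular $b=\dim\Hom(E,E\otimes P)_0$ is bounded on $\ft_n(a)$.

Near $E$, the stack $\ft_n$ has a smooth chart $Y=\{\kappa=0\}$. Here $\kappa:U\to\mathbb A^{b_0}$ is a map from a smooth variety, $b_0=\dim\Ext^2(E,E)_0\leq b$, and the cokernel of $d\kappa$ on $Y$ is the obstruction sheaf. By Serre duality, a primitive linear relation among the $d\kappa_i$ over a $Y$-scheme gives a family of Higgs fields. The pairs $(y,[\phi])$ consisting of a point of $Y$ and a Higgs field form a closed subscheme $\mathcal Z\subset U\times\p^{b-1}$. Let $c(E,\phi)$ be the log canonical threshold of its ideal at $(E,[\phi])$.

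We use standard facts about thresholds on smooth varieties \cite{Mu2,Laz}. The jets modulo $t^e$ of a subscheme have codimension $\geq e\cdot\lct$. The threshold does not increase under pullback. It is subadditive for sums of ideals, and additive if the ideals are in separate variables. For a function it is at least the reciprocal of the multiplicity.

\begin{lemma}\label{jets}
If $c(E,\phi)\geq4b+c$ for every Higgs field $\phi$ on $E$, then (1) and (2) of Proposition \ref{sing} hold in a neighborhood of $E$.
\end{lemma}
\begin{proof}
After shrinking $U$, the jets modulo $t^e$ that lift to $\mathcal Z$ have codimension $\geq(3b+c)e$ among the jets of $U$. The case $e=1$ gives (2) and shows that $Y$ is a normal complete intersection of codimension $b_0$. By Musta\c t\u a's theorem \cite{Mu1}, it has rational singularities if its jet schemes are irreducible. So it suffices to show that the jets modulo $t^j$ of $Y$ based at singular points have codimension $>b_0j$ among the jets of $U$.

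For such a jet $\gamma$, let $e\in[1,j]$ be maximal such that the rows of $d\kappa(\gamma)$ satisfy a primitive relation modulo $t^e$. Then $\gamma$ modulo $t^e$ lifts to $\mathcal Z$, which is enough if $2e\geq j$. Otherwise the Smith normal form gives a matrix $\Xi$ with $\Xi\,d\kappa(\gamma)\equiv t^e\Xi'\pmod{t^{e+1}}$, where $\Xi'$ has rank $b_0$. For each $k$ with $e<k<j-e$, the equation $\Xi\kappa(\gamma)\equiv0\pmod{t^{k+e+1}}$ imposes $b_0$ independent affine conditions on the coefficient of $t^k$ in $\gamma$, given the lower coefficients. So the codimension is at least
\[(3b+c)e+b_0(j-2e-1)>b_0j.\qedhere\]
\end{proof}

A Higgs field $\phi$ extends along a first order deformation exactly when the deformation is in the kernel of
\[\ad\phi:\Ext^1(E,E)_0\to\Ext^1(E,E\otimes P).\]
Hence $c(E,\phi)\geq\operatorname{rank}\ad\phi$. The next two lemmas deal with the case where this rank is small.

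\begin{lemma}\label{dich}
Given $a$ and $c'$, there are a number $s$ and a bounded family of line bundles on $X$ with the following property. Let $h$ be $a$-admissible, and let $E=\bigoplus E_i\in\ft_n$ satisfy $\mu_{h,\max}(E)-\mu_h(E)\leq a$. Assume that no $E_i$ has a nonzero subsheaf of smaller rank with $\mu_h\geq-s$. If $\operatorname{rank}\ad\phi<c'$ for some Higgs field $\phi$, then every $V_i=(\rho_*E_i)^{\vee\vee}$ is a line bundle in this family.
\end{lemma}
\begin{proof}
Put $V=\bigoplus V_i$ and $\bk=\bc(X)$. Define the \emph{size} of $u\in\End(V_\bk)$ to be the $h$-degree of its polar divisor as a rational endomorphism of $E^{\vee\vee}$. Let $\ma(m)$ be the $\bk$-span of the elements of size $\leq m$. These spaces increase with $m$ and have dimension $\leq r^2$. So for any function $\psi$ there is an $m\geq m_0a$, bounded in terms of $\psi$, with $\ma(m)=\ma(\psi(m))$. We take $\psi$ to grow fast enough for Steps 1 and 2, a condition depending only on $a$ and $c'$. We choose $s$ last. Then $\ma=\ma(m)$ is an algebra. It contains the projections to the $E_i$, and it contains $\phi$, where $P$ is trivialized generically.

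If $s$ is large, every nonzero rational map $u:E_j\dashrightarrow E_i$ of a given bounded size is generically bijective. Otherwise its kernel or its image would give a forbidden subsheaf. The poles of $u^{-1}$ are bounded by the zeros of $\det u$, so $\operatorname{size}(u^{-1})\leq r\operatorname{size}(u)+O(1)$.

\emph{Step 1: $\ma$ is semisimple.} Its radical is the kernel of the trace form. By Cramer's rule it is spanned by elements of size $O(m)$. A nonzero block $E_j\dashrightarrow E_i$ of such an element would have an inverse in $\ma$. The radical would then contain a nonzero idempotent, which is impossible.

\emph{Step 2: $[\phi,\mf_\bk]\subset\ma$, where $\mf\subset\mathcal End\,V$ is the part of the Harder-Narasimhan filtration with $H$-slopes $\geq-2m$.} Take $k$ large compared with $m$ and $c'$, and a general $D\in|kH|$. We may regard $D$ as a curve on $S$ along which $E=V$. Its genus $g$ is asymptotic to $k^2H^2/2$. By Flenner's theorem \cite[\S7.1]{HL}, the Harder-Narasimhan filtration restricts to that on $D$.

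Suppose the claim is false. Then the kernel $\mathcal G$ of $\ad\phi$ modulo $\ma$ is a proper subbundle of $\mf(D)|_D$. A section $u$ of $\mf(D)|_D$ has a coboundary in $\Ext^1(E,E)$. If $\ad\phi$ kills it, then $[\phi,u]$ extends to a map $E\to E\otimes P(D)$. This map lies in $\ma(\psi(m))=\ma$, so $u\in H^0(\mathcal G)$. Thus $H^0(\mathcal G)$ has codimension $<c'$ in $H^0(\mf(D)|_D)$.

Let $\mf'\subset\mf''$ be consecutive Harder-Narasimhan steps of $\mf(D)|_D$ with $\mf'\subset\mathcal G$ and $\mf''\not\subset\mathcal G$. All slopes of $\mf(D)|_D$ are at least $2g-O(mk)$, so $h^1(\mf')=O(mk)$. Let $\mf''/\mf'$ have rank $r'$ and slope $\mu$. It has at least $r'(\mu-g)$ sections. By Clifford's theorem for semistable bundles, a proper subbundle of it has at most $(r'-1)(\mu-g)+O(mk)$ sections. So the codimension above is at least $g-O(mk)>c'$, a contradiction.

\emph{Step 3: $\ma=\End(V_\bk)$.} Otherwise $V_{\overline\bk}$ is a direct sum of at least two simple $\ma_{\overline\bk}$-modules. Since $\phi$ is not scalar, there are two summands $V',V''$ such that $\ad\phi$ is nonzero on both $\Hom(V',V'')$ and $\Hom(V'',V')$. These are simple bimodules, and they are orthogonal to $\ma$ for the trace form. Step 2 gives $[\phi,\ma^\perp]\subset\mf_\bk^\perp$. So both bimodules lie in $(\ma\mf_\bk^\perp\ma)_{\overline\bk}$.

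Now $\mf^\perp$ is the part of $\mathcal End\,V$ with slopes $>2m$, and multiplication by an element of size $\leq m$ lowers $H$-slopes by at most $m$. Hence $\ma\mf_\bk^\perp\ma$ lies in the part with positive slopes, which is isotropic. But the two bimodules pair perfectly, a contradiction.

\emph{Step 4: conclusion.} By Step 3, each $\End(V_{i,\bk})$ has a basis of elements of size $\leq m$. The traces of products of two or three basis elements are rational functions on $X$ of bounded degree, and they determine the multiplication. So these algebras belong to a family of central simple $\bk$-algebras over a base of finite type.

In such a family the split algebras form a constructible set. Indeed, an Azumaya algebra of degree $r_i$ on an open set $X^\circ\subset X$ is generically split if and only if its class in $H^2(X^\circ,\mu_{r_i})$ comes from the finite group $\Pic(X)/r_i$. This condition is constructible by generic base change. If $r_i\geq2$, the split locus is the increasing union over $l$ of the constructible subsets where there is a zero divisor whose coefficients have degree $\leq l$. As $\bc$ is uncountable, the union stabilizes.

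Thus if $\operatorname{rank}E_i\geq2$, then $E_i$ has a nonzero noninvertible rational endomorphism of bounded size. This is impossible for large $s$. So each $V_i$ is a line bundle. By Step 3, every $V_i\otimes V_j^{-1}$ has a rational section whose poles have degree $\leq m$. Since $\bigotimes V_i=\Lambda$, the $V_i$ lie in a bounded family.
\end{proof}

\begin{lemma}\label{split}
Fix $c'$ and a bounded family of line bundles on $X$. Let
\[E=\bigoplus_{i=1}^rI_{Z_i}\otimes\rho^*V_i(B_i)\in\ft_n,\]
where the $V_i$ are in this family, the $Z_i\subset S$ are finite, and the divisors $B_i$ are $\rho$-exceptional. If $n\gg0$, then $c(E,\phi)\geq c'$ for every Higgs field $\phi$.
\end{lemma}
\begin{proof}
Let $\Sigma\subset X$ be a finite set containing the $\rho(Z_i)$ and the centers of $\rho$. On an affine neighborhood $X^\circ$ of $\Sigma$, trivialize $\mo(H)$ and the $V_i$ by rational sections of bounded degree. Then $\phi$ is a nonscalar matrix of functions of bounded degree. Let $T_1$ be a $\tau$-dimensional space of regular functions on $X^\circ$, of degree bounded in terms of $\tau$.

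Fix $i\neq j$, to be specified below. For a constant matrix $y$ and $u\in T_1$ put $g=1+uy$. The $(i,j)$ entry of $\operatorname{adj}(g)\phi g$ has the form
\[\Psi(u)=\sum_{k=k_1}^ru^k\phi_k,\]
where the $\phi_k$ are linear combinations of the entries of $\phi$. Since $\phi$ is not scalar, we can choose $y$ so that $\phi_{k_1}\neq0$ for some $k_1\leq r$.

Let $\nu$ be the length of $Z_i$, and let $T$ be the germ of $T_1\times S^{[\nu]}$ at $(0,Z_i)$. For $(u,Z)\in T$, replace $Z_i$ by $Z$ in $E$, apply $g$ near $\rho^{-1}\Sigma$, and glue the result to $\rho^*V$ elsewhere, where $V=\bigoplus V_i$. This is a deformation of $E$ over the smooth germ $T$. Its Higgs fields give elements of $H^0(X,\mathcal End\,V\otimes P)$, a space of bounded dimension $b'$. So $b'$ equations on the pullback of $\mathcal Z$ force this element to equal $\phi$. Where they hold, we have
\begin{equation}\label{cond}\Psi(u)\,I_{Z_j}(B_j)\subset I_Z(B_i).\end{equation}
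It follows that $c(E,\phi)\geq\lct(\mathfrak c)-b'$ for any ideal $\mathfrak c$ on $T$ whose vanishing is implied by (\ref{cond}). Fix $\tau>r(c'+b')$. Let $\mathcal E$ be the exceptional divisor of the blow-up of $T_1$ at the origin. It has discrepancy $\tau-1$.

\emph{Case 1: some $B_j-B_i$ has a sufficiently large coefficient.} The polynomial $\Psi$ takes values in a space of functions of bounded degree. The nonzero members of that space have bounded order along exceptional curves. So (\ref{cond}) implies $\Psi(u)=0$. The ideal $\mathfrak c$ of this condition pulls back to $\mo(-k_1\mathcal E)$. Hence $\lct(\mathfrak c)\geq\tau/r>c'+b'$.

\emph{Case 2: all $B_j-B_i$ are bounded.} Choose $i$ with $\nu$ maximal. Then $\nu\geq n/r-O(1)$. Counting conditions gives a nonzero function $w$ on $X^\circ$ of degree $O(\sqrt\nu)$ that lies in $I_{Z_j}(B_j-B_i)$. Then (\ref{cond}) implies $\Psi(u)w|_Z=0$, and we let $\mathfrak c$ be the ideal of this condition. It pulls back to $\mo(-k_1\mathcal E)\mathfrak c'$. On a fiber $\{[u]\}\times S^{[\nu]}$ with $[u]\in\mathcal E$, the ideal $\mathfrak c'$ restricts to the ideal $\mathfrak c_\gamma$ of the condition $\gamma|_Z=0$, where $\gamma=u^{k_1}\phi_{k_1}w$. All multiplicities of $\gamma$ are $O(\sqrt\nu)$.

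The map $S^{[\nu]}\to\operatorname{Sym}^\nu S$ is crepant, and $S^\nu\to\operatorname{Sym}^\nu S$ is \'etale in codimension one. So log discrepancies on $S^{[\nu]}$ can be computed on $S^\nu$. The functions $\gamma(z_1),\dots,\gamma(z_\nu)$ are the eigenvalues of $\gamma$ on $\mo_Z$, so they are integral over $\mathfrak c_\gamma$. Therefore
\[\lct(\mathfrak c_\gamma)\geq\lct(\gamma(z_1),\dots,\gamma(z_\nu))\geq\epsilon'\sqrt\nu\]
for a fixed $\epsilon'>0$. The same bound holds for $\mathfrak c'$ along $\mathcal E$. So every divisorial valuation $v$ over $T$ has log discrepancy at least $\epsilon'\sqrt\nu\,v(\mathfrak c')+(\tau-1)v(\mathcal E)$. This gives
\[\lct(\mathfrak c)\geq\min\{\epsilon'\sqrt\nu,(\tau-1)/r\}\geq c'+b'\]
for $n\gg0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sing}]
Define $a_1=a<a_2<\dots<a_r$ as follows. Given $a_k$, let $c_k$ bound $4b+c$ on $\ft_n(a_k)$, and let $s_k$ be given by Lemma \ref{dich} for $(a_k,c_k)$. Choose $a_{k+1}$ so large that replacing a summand $E_i$ by $A\oplus E_i/A$, with $A$ saturated of slope $\geq-s_k$, turns the bound $a_k$ on $\mu_{h,\max}-\mu_h$ into the bound $a_{k+1}$.

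Start with $E\in\ft_n(a)$ and a corresponding $h$. At the $k$-th step make such a replacement if one is possible. The process stops with at most $r$ summands. We reach a specialization $E_0$ of $E$ that satisfies the hypothesis on subsheaves in Lemma \ref{dich} for some $(a_k,c_k)$. For each Higgs field $\phi$ on $E_0$, either $\operatorname{rank}\ad\phi\geq c_k$ or Lemma \ref{split} applies. In both cases $c(E_0,\phi)\geq c_k$ for $n\gg0$. By Lemma \ref{jets}, (1) and (2) hold in a neighborhood of $E_0$, and this neighborhood contains $E$.

For (3), let $E\in\ft_n(a)$ fail to be $\mu_h$-stable. Move along the segment to $h$ from a class that places $E$ in $\ft_n(a)$. We find an $a$-admissible $h'$ and an exact sequence $0\to A\to E\to B\to0$ of nonzero torsion-free sheaves whose Harder-Narasimhan slopes for $h'$ are bounded. All $\Ext^2$ groups between $A$ and $B$ have bounded dimension. So the stack of such filtered sheaves has dimension at most $d_n+\chi(A,B)+O(1)$.

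Put $\zeta=c_1(B)/r_B-c_1(A)/r_A$ and let $\Delta$ denote the discriminant. Then
\[\frac{\Delta(E)}r=\frac{\Delta(A)}{r_A}+\frac{\Delta(B)}{r_B}-\frac{r_Ar_B}r\zeta^2,\]
\[\frac{2\chi(A,B)}{r_Ar_B}=\zeta^2-\zeta.K_S+2\chi(\mo_S)-\frac{\Delta(A)}{r_A^2}-\frac{\Delta(B)}{r_B^2}.\]
By the Bogomolov inequality and the Hodge index theorem, $\Delta(A)$, $\Delta(B)$ and $-\zeta^2$ are bounded below, and $\zeta.K_S=O(1+|\zeta^2|^{1/2})$. Hence $\chi(A,B)\to-\infty$ uniformly as $n\to\infty$. This proves (3).
\end{proof}

\begin{thebibliography}{MO4}
\bibitem[Abe]{Abe} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
\bibitem[AIK]{AIK} A. Altman, A. Iarrobino, S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo, 1976).
\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan, S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).
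\bibitem[Bel]{Bel} P. Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BGJ]{BGJ} A. Bertram, T. Goller, D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, arXiv:1610.04185.
\bibitem[Bou]{Bou} J.-F. Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. 88 (1987).
\bibitem[BGS]{BGS} J. Brian\c con, M. Granger, J.-P. Speder, \emph{Sur le sch\'ema de Hilbert d'une courbe plane}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
\bibitem[Dan]{Dan} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).
\bibitem[GL]{GL} D. Gieseker, J. Li, \emph{Moduli of high rank vector bundles over surfaces}, J. Amer. Math. Soc. 9 (1996).
\bibitem[GNY]{GNY} L. G\"ottsche, H. Nakajima, K. Yoshioka, \emph{K-theoretic Donaldson invariants via instanton counting}, arXiv:math/0611945.
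\bibitem[GY]{GY} L. G\"ottsche, Y. Yuan, \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, arXiv:1512.06648.
\bibitem[Hol]{Hol} Y. Holla, \emph{Counting maximal subbundles via Gromov-Witten invariants}, Math. Ann. 328 (2004).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem[LP]{LP} J. Le Potier, \emph{Faisceaux semi-stables de dimension 1 sur le plan projectif}, Rev. Roumaine Math. Pures Appl. 38 (1993).
\bibitem[Mak]{Mak} S. Makarova, \emph{Strange duality for elliptic surfaces}, arXiv:2103.16417.
\bibitem[MO1]{MO1} A. Marian, D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).
\bibitem[MO2]{MO2} A. Marian, D. Oprea, \emph{A tour of theta dualities on moduli spaces of sheaves}, arXiv:0710.2908.
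\bibitem[MO3]{MO3} A. Marian, D. Oprea, \emph{Generic strange duality for K3 surfaces}, with an appendix by K. Yoshioka, arXiv:1005.0102.
\bibitem[MO4]{MO4} A. Marian, D. Oprea, \emph{On the strange duality conjecture for abelian surfaces}, arXiv:1207.5307.
\bibitem[Mu1]{Mu1} M. Musta\c t\u a, \emph{Jet schemes of locally complete intersection canonical singularities}, Invent. Math. 145 (2001).
\bibitem[Mu2]{Mu2} M. Musta\c t\u a, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).
\bibitem[NY]{NY} H. Nakajima, K. Yoshioka, \emph{Perverse coherent sheaves on blow-up II}, J. Algebraic Geom. 20 (2011).
\bibitem[NR]{NR} M. S. Narasimhan, T. R. Ramadas, \emph{Factorisation of generalised theta functions I}, Invent. Math. 114 (1993).
\bibitem[OG]{OG} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996).
\bibitem[Ox]{Ox} W. Oxbury, \emph{Varieties of maximal line subbundles}, Math. Proc. Cambridge Philos. Soc. 129 (2000).
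\bibitem[Yam]{Yam} K. Yamada, \emph{Perspective and open problems on birational properties and singularities of moduli scheme of sheaves on surfaces}, arXiv:2404.05549.
\bibitem[Y1]{Y1} Y. Yuan, \emph{Determinant line bundles on moduli spaces of pure sheaves on rational surfaces and strange duality}, Asian J. Math. 16 (2012).
\bibitem[Y2]{Y2} Y. Yuan, \emph{Strange duality on $\mathbb P^2$ via quiver representations}, arXiv:1807.09172.
\bibitem[Y3]{Y3} Y. Yuan, \emph{Higher direct images of the structure sheaf via the Hilbert-Chow morphism}, arXiv preprint, December 2024.
\end{thebibliography}
\end{document}
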